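\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[portrait,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Monotonicity of the Speed on a Galton-Watson Tree without Leaves]
{The Speed of a Biased Walk on a Galton-Watson Tree without Leaves is Monotonic
in Both the Progeny Distribution and the Bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K37; 60J80; 60G50}
\keywords{Biased random walk, Galton-Watson tree, speed, stochastic domination, effective resistance.}

\begin{abstract}
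Let $v(\beta,P)$ be the speed of the $\beta$-biased random walk on a Galton-Watson tree whose
progeny distribution $P$ is supported on the positive integers. We prove that $v(\beta,P)$ increases with $P$ in the
stochastic order, for every $\beta>0$. This answers a question of Ben Arous, Fribergh and
Sidoravicius, which Mehrdad, Sen and Zhu had answered for large $\beta$. We also prove that, for every $P$,
the speed is strictly increasing in $\beta$ throughout the transient regime, as conjectured by Lyons, Pemantle and Peres.
No moment assumption is made.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Introduction}

Let $P$ be a probability measure on $\{1,2,\ldots\}$, let $Z$ have law $P$, and put $m=m(P)=E[Z]\in[1,\infty]$.
The Galton-Watson tree $GW(P)$ with this progeny distribution has no leaves. For a vertex $x$ we write $|x|$ for its
generation, $x_*$ for its parent and $x_1,x_2,\ldots$ for its children. Given the tree and $\beta>0$, the
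$\beta$-biased walk $(X_n)_{n\ge0}$ starts at the root, which it always leaves through a uniformly chosen edge.
At any other vertex $x$, with $k$ children, its transition probabilities are
\[
P(X_{n+1}=x_*\mid X_n=x)=\frac1{1+\beta k},\qquad P(X_{n+1}=x_i\mid X_n=x)=\frac{\beta}{1+\beta k}.
\]
By Lyons \cite{Lyons}, the walk is transient when $\beta>1/m$. In that case the regeneration argument of
Lyons, Pemantle and Peres \cite{LPP96} shows that
\begin{equation}\label{speed}
v(\beta,P):=\lim_{n\to\infty}\frac{|X_n|}{n}
\end{equation}
exists almost surely and is deterministic. For $\beta\le 1/m$ the speed is $0$.

There are two natural monotonicity problems. The first was posed by Ben Arous, Fribergh and Sidoravicius \cite{BFS}:
does a stochastically larger progeny distribution give a larger speed? Mehrdad, Sen and Zhu obtained the following
by a coupling argument.

\begin{theorem*}[\cite{MSZ}]
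Suppose that $P_1\ne P_2$ and $P_1$ stochastically dominates $P_2$. There is an explicit $\beta_0(P_1,P_2)>23/4$
such that $v(\beta,P_1)>v(\beta,P_2)$ for $\beta>\beta_0(P_1,P_2)$.
\end{theorem*}

They lowered the threshold under further assumptions, and noted that the comparison also holds at $\beta=1$ and
near $\beta=1/m(P_2)$. We know of no later progress on this question.

The second problem is the conjecture of Lyons, Pemantle and Peres \cite{LPP96,LPP97} that $v(\beta,P)$ increases
with $\beta$ on $(1/m,\infty)$. It was proved for large $\beta$ in \cite{BFS}. A\"id\'ekon used his formula for the
speed \cite{Aidekon} to reach $\beta\ge2$ in an unpublished note, and Song, Wang and Xiang \cite{SWX} extended his
argument to $\beta\ge(1+\sqrt{1-1/d})/d$ when $Z\ge d\ge2$. See \cite{MK} for a computer-assisted extension in a special
case, and \cite{Nagel} for trees in which a vertex may have infinitely many children. The strongest result that we know
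is very recent.

\begin{theorem*}[Schwarzfischer \cite{Sch}]
If $Z\ge4$ almost surely and $m<\infty$, then $v(\cdot,P)$ has a positive derivative on $(1/m,\infty)$.
\end{theorem*}

It is stated in \cite{Sch}, without proof, that the method extends to $Z\ge2$, and that it does not appear to be enough when vertices
with a single child are allowed.

In this paper we solve both problems for all $P$ and all $\beta$. The results are stated in Section \ref{MainResults}.
Section \ref{Resistances} expresses the speed through effective resistances, and Section \ref{Proofs} contains the proofs.

\subsection{Main Results}\label{MainResults}

Unless we say otherwise, progeny distributions are supported on the positive integers. Their means may be infinite.

\begin{theorem}\label{ProgenyThm}
Suppose that $P_1\neq P_2$ and $P_1$ stochastically dominates $P_2$. Then
\[
v(\beta,P_1)\ge v(\beta,P_2)\qquad\text{for every }\beta>0 .
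\]
The inequality is strict if and only if $\beta>1/m(P_1)$.
\end{theorem}

\begin{remark}
The absence of leaves is needed, for every $\beta>1$. For a supercritical tree with leaves, with generating function
$f$ and extinction probability $q$, the speed conditioned on survival is positive exactly when $1/m<\beta<1/f'(q)$
\cite{LPP96}. Choose $\eps>0$ with $1-2\eps>1/\beta$, and let
\[
P_1=\eps\delta_0+(1-2\eps)\delta_1+\eps\delta_k,\qquad P_2=(1-\eps)\delta_0+\eps\delta_k .
\]
Then $P_1$ dominates $P_2$. We have $f'(q)\ge1-2\eps$ for $P_1$, while $f'(q)\to0$ as $k\to\infty$ for $P_2$. Hence
$v(\beta,P_1)=0<v(\beta,P_2)$ for large $k$. We do not treat trees with leaves for $\beta\le1$.
\end{remark}

The method also proves the Lyons-Pemantle-Peres conjecture.

\begin{theorem}\label{BiasThm}
For every $P$, the function $\beta\mapsto v(\beta,P)$ is strictly increasing on $(1/m,\infty)$.
\end{theorem}

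Let $P^{(k)}$ be the law of the size of the $k$th generation of $GW(P)$. In \cite{MSZ} the laws $P_1^{(k)}$ and
$P_2^{(k)}$ were compared for $\beta>23/4$ and a suitable $k$, under moment and growth conditions. All of these restrictions can be
removed, and the bias can be varied at the same time.

\begin{corollary}\label{Joint}
Let $P_1,P_2$ be as in Theorem \ref{ProgenyThm}, let $k\ge1$, and let $\beta_1\ge\beta_2>0$ with $\beta_1>m(P_1)^{-k}$. Then
$v(\beta_1,P_1^{(k)})>v(\beta_2,P_2^{(k)})$.
\end{corollary}

\section{Expressing the Speed through Resistances}\label{Resistances}

Fix $\beta>1/m$. Throughout the paper,
\[
b:=1-\beta .
\]
We use standard facts on electrical networks, for which see \cite{LP}. Give the edge $\{x_*,x\}$ the resistance
$\beta^{-|x|}$, and let $R=R_\beta\in(0,\infty)$ be the effective resistance from the root to infinity. Thomson's principle reads
\begin{equation}\label{thomson}
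R_\beta=\min_\theta\sum_{j\ge1}\beta^{-j}q_j,\qquad q_j:=\sum_{|x|=j}\theta(x)^2 ,
\end{equation}
where $\theta$ ranges over the nonnegative unit flows from the root to infinity. For every such flow,
$1=q_0\ge q_1\ge q_2\ge\cdots$. In particular $R\le1/(\beta-1)$ when $\beta>1$, so that $1+bR\ge0$ for all $\beta$.
The series and parallel laws give
\begin{equation}\label{rec}
\frac1R=\beta\sum_{i=1}^Z\frac1{1+R_i},
\end{equation}
where the $R_i$, which belong to the subtrees of the children of the root, are independent copies of $R$, independent of $Z$.

Call a random variable $R\in(0,\infty)$ \emph{feasible} (for $\beta$) if $1+bR\ge0$. Call it a \emph{solution} if, in
addition, it satisfies \eqref{rec} in distribution for some $P$. A prime will always denote an independent copy. For feasible $R$, put
\begin{equation}\label{defV}
\Delta=\Delta(R,R'):=1+R+R'+bRR',\qquad
V_\beta(R):=\frac{E[1/\Delta]}{E[(1+R+R')/\Delta]} .
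\end{equation}
The function $\Delta$ is nondecreasing in each variable and $\Delta\ge1+\max(R,R')$, so both integrands lie in $(0,2]$. By symmetry,
\begin{equation}\label{defK}
V_\beta(R)=\frac1{1+2K},\qquad K:=\frac{E[R/\Delta]}{E[1/\Delta]} .
\end{equation}

For $1<m<\infty$, the next proposition is A\"id\'ekon's formula \cite{Aidekon} in the symmetric form given by Rousselin
\cite{Rousselin}. We include a short proof which also covers $m=\infty$. The invariant measure used in it is due to
Rousselin \cite{Rousselin} and Lin \cite{Lin}.

\begin{proposition}\label{Formula}
If $\beta>1/m$, then $v(\beta,P)=V_\beta(R_\beta)>0$.
\end{proposition}

\begin{proof}
Let $\omega(x)$ be the subtree rooted at $x$, and let $R(x)$ be the value of $R_\beta$ for this tree. Then $Y(x)=1/(1+R(x))$ is the
probability that the walk started at $x$ never visits $x_*$. Let $(\xi_n)$ be the ray along which the walk escapes. Given
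the tree, this ray passes from $x$ to $x_i$ with probability proportional to $Y(x_i)$.

Let $\omega_1,\ldots,\omega_Z$ be the subtrees of the children of the root, and let $\omega_0$ be an independent tree with
resistance $R'$. Write $Y_0,\ldots,Y_Z$ for the corresponding values of $Y$, and put $N=\beta^{-1}-1+\sum_{i=0}^ZY_i$. By \eqref{rec},
$1/\Delta=Y_0\sum_{i=1}^ZY_i/N$. For a bounded function $G$ of a tree, exchanging the indices $0$ and $i$ gives
\[
E\Big[\frac{G(\omega(\xi_1))}{\Delta}\Big]=E\Big[\sum_{i=1}^Z\frac{Y_0Y_i\,G(\omega_i)}{N}\Big]
=E\Big[\sum_{i=1}^Z\frac{Y_0Y_i\,G(\omega_0)}{N}\Big]=E\Big[\frac{G(\omega_0)}{\Delta}\Big].
\]
For the rest of the proof, give the tree the law with density $E[1/\Delta\mid R]/E[1/\Delta]$ with respect to $GW(P)$.
We have just seen that $(\omega(\xi_n))_{n\ge0}$ is then stationary. In particular $E[R(\xi_n)]=K$.

Let $D_n$ be the number of steps from generation $n-1$ to generation $n$. Given the tree, a step from $x_*$ to $x$ is the last
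crossing of that edge with probability $Y(x)$. So the expected number of such steps is $P(\xi_{|x|}=x\mid\omega)/Y(x)$, and
$E[D_n]=E[1+R(\xi_n)]=1+K$. The family $(D_n)$ is uniformly integrable. Indeed, the number of steps counted by $D_n$ that enter
a vertex with $Y\ge\eps$ is dominated by a geometric variable of mean $1/\eps$. The expected number of the other steps is
$E[(1+R(\xi_n))1_{\{Y(\xi_n)<\eps\}}]$, which does not depend on $n$ and tends to $0$ with $\eps$.

The sum $\sum_{j\le n}(2D_j-1)$ counts the steps taken within the first $n$ generations. It lies between the times of the first and
the last visit to generation $n$, so after division by $n$ it tends almost surely to $1/v(\beta,P)$. Uniform integrability
gives $1/v(\beta,P)=1+2K$.
\end{proof}

When $\beta<1$ it is convenient to change variables. For feasible $R$ let
\[
u:=\frac1{1+bR}\in(0,1),\qquad \mu_n:=E[u^n],\qquad d_n:=\mu_n-\mu_{n+1}\qquad(n\ge0).
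\]
Then $1/\Delta=buu'/(1-\beta uu')$ and $bRR'/\Delta=(1-u)(1-u')/(1-\beta uu')$. Expanding the denominators, we obtain
\begin{equation}\label{series}
V_\beta(R)=\frac{bA}{1-H},\qquad A:=\sum_{n\ge1}\beta^{n-1}\mu_n^2,\qquad H:=\sum_{n\ge0}\beta^nd_n^2 .
\end{equation}
Define, for $n\ge1$,
\begin{equation}\label{defc}
k:=\frac{1-H}{A},\qquad \eps_n:=\beta^{n-1}(d_{n-1}-\beta d_n),\qquad c_n:=k\beta^{n-1}\mu_n-\eps_n .
\end{equation}
Up to a positive factor, $c_n$ is the partial derivative of \eqref{series} with respect to $\mu_n$. Note that
$\eps_n=\beta^{n-1}E[u^{n-1}(1-u)(1-\beta u)]>0$. Summation by parts gives $\sum_{n\ge1}\eps_n\mu_n=d_0-H$, and therefore
\begin{equation}\label{sumc}
\sum_{n\ge1}c_n\mu_n=\mu_1 .
\end{equation}

\section{Proofs}\label{Proofs}

Enlarging the tree lowers $R$, so Theorem \ref{ProgenyThm} asks whether $V_\beta$ increases when $R$ is lowered. For $\beta\ge1$ this is
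visible in \eqref{defV}. For $\beta<1$ it depends on the signs of the $c_n$, which can be negative for a general feasible $R$.
We control them with the following inequality. It compares a solution $R$ with $R^+:=(1+R)/\beta$, the resistance
when the root has exactly one child.

\begin{lemma}\label{Exchange}
Let $R$ be a solution. Let $\phi$ be a positive nondecreasing function on $(0,\infty)$ such that $\phi(r)/r$ is nonincreasing
and $\phi(R)$, $\phi(R^+)$ are integrable. Let $\psi$ be bounded and nonincreasing. Then
\[
\frac{E[\phi(R)\psi(R)]}{E[\phi(R)]}\ \ge\ \frac{E[\phi(R^+)\psi(R^+)]}{E[\phi(R^+)]} .
\]
\end{lemma}

\begin{proof}
Let $s_0,s_1,\ldots$ be independent copies of $1/R^+$, independent of $Z$, and let $\Sigma=s_0+\cdots+s_Z$. By \eqref{rec},
$\Sigma-s_0$ has the law of $1/R$, and it is independent of $s_0$. Put $\Phi(s)=\phi(1/s)$, $\Psi(s)=\psi(1/s)$ and
\[
J(s)=\Phi(s)\,\Phi(\Sigma-s)\,\big(\Psi(\Sigma-s)-\Psi(s)\big),\qquad 0<s<\Sigma .
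\]
The assertion is that $E[J(s_0)]\ge0$. Given $Z$, the variables $s_0,\ldots,s_Z$ are exchangeable, so it is enough to show that
$\sum_{i=0}^ZJ(s_i)\ge0$.

We have $J(\Sigma-s)=-J(s)$. On $(0,\Sigma/2]$, the function
\[
\frac{J(s)}{s}=\Phi(s)\cdot(\Sigma-s)\Phi(\Sigma-s)\cdot\frac{1}{s(\Sigma-s)}\cdot\big(\Psi(\Sigma-s)-\Psi(s)\big)
\]
is a product of four nonnegative nonincreasing functions. If no $s_i$ exceeds $\Sigma/2$, every term of the sum is nonnegative.
Otherwise we may assume that $s_0>\Sigma/2$. Then $s_*=s_1+\cdots+s_Z<\Sigma/2$, and
$\sum_{i\ge1}J(s_i)\ge\sum_{i\ge1}s_iJ(s_*)/s_*=J(s_*)=-J(s_0)$.
\end{proof}

For $\beta<1$, replacing $R$ by $R^+$ replaces $u$ by $\beta u$. Lemma \ref{Exchange} applies with $\phi=1-u$ and with $\phi=1-u^2$,
since $\phi/R$ equals $bu$ and $bu(1+u)$ respectively. For $\psi$ we may take any bounded nondecreasing function of $u$.

\begin{lemma}\label{Positive}
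Let $\beta<1$, let $R$ be a solution, and put $\kappa_n=(1-\mu_n)/(1-\beta^n\mu_n)\in(0,1)$. Then $\kappa_n\ge\kappa_1$ for all $n\ge1$, and $c_1>0$.
\end{lemma}

\begin{proof}
The first claim is Lemma \ref{Exchange} with $\phi=1-u$ and $\psi=1+u+\cdots+u^{n-1}$. It says that
$\mu_n\le(1-\kappa_1)/(1-\kappa_1\beta^n)$, with equality for $n=1$. Since $\eps_1\le d_0=\kappa_1b/(1-\kappa_1\beta)$, a telescoping sum gives
\[
\eps_1\sum_{n\ge2}\beta^{n-1}\frac{\mu_n^2}{\mu_1^2}
\le(1-\kappa_1\beta)\sum_{n\ge2}\frac{\kappa_1b\,\beta^{n-1}}{(1-\kappa_1\beta^{n-1})(1-\kappa_1\beta^n)}=\kappa_1\beta<1 .
\]
Thus $\eps_1A<\mu_1^2(1+\eps_1)$. On the other hand, $(d_n)$ is nonincreasing and $\sum_{n\ge1}d_n\le\mu_1$. Hence
$H\le d_0^2+\beta d_1\mu_1$, that is, $1-H\ge\mu_1(1+\eps_1)$. Therefore $\eps_1A<\mu_1(1-H)$, which means that $c_1>0$.
\end{proof}

\begin{lemma}\label{Compare}
Let $\tilde R\le R$ be feasible. Suppose either that $\beta\ge1$, or that $\beta<1$ and the coefficient $c_1$ of $R$ is positive.
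In the second case $c_n>0$ for all $n$. In both cases $V_\beta(\tilde R)\ge V_\beta(R)$, and the inequality is strict if $P(\tilde R<R)>0$.
\end{lemma}

\begin{proof}
For $\beta\ge1$, write the denominator of \eqref{defV} as $1+(\beta-1)E[RR'/\Delta]$. In each variable, $1/\Delta$ is nonincreasing (strictly
if $\beta=1$) and $RR'/\Delta$ is strictly increasing. This proves the claim.

Let $\beta<1$. The function $\chi(u)=ku-(1-u)(1-\beta u)$ is increasing on $[0,1]$, and $c_n=\beta^{n-1}E[u^{n-1}\chi(u)]$.
Chebyshev's association inequality gives $c_n\ge\beta^{n-1}\mu_{n-1}c_1>0$. Mark the quantities that belong to $\tilde R$ with a tilde, but keep the same $k$ and $\chi$, and set
$\tilde c_n=\beta^{n-1}E[\tilde u^{n-1}\chi(\tilde u)]$. As $\tilde u\ge u$, we have $\tilde c_1\ge c_1$, and so $\tilde c_n>0$ in the same way. Summing by parts,
\[
k\tilde A-(1-\tilde H)=k(\tilde A-A)+\tilde H-H=\sum_{n\ge1}(\tilde\mu_n-\mu_n)(c_n+\tilde c_n)\ge0,
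\]
with strict inequality if $P(\tilde u>u)>0$. By \eqref{series}, $V_\beta(\tilde R)\ge b/k=V_\beta(R)$, with the same condition for strictness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ProgenyThm}]
If $\beta\le1/m(P_2)$, then $v(\beta,P_2)=0$, while $v(\beta,P_1)>0$ exactly when $\beta>1/m(P_1)$. So let $\beta>1/m(P_2)$.
Couple the trees so that $GW(P_2)$ is a subtree of $GW(P_1)$, and denote their resistances by $R$ and $\tilde R$ respectively. By Rayleigh's principle
$\tilde R\le R$, and the same holds for the subtrees of the common children of the root. With positive probability the root has more children
in $GW(P_1)$, and then $\tilde R<R$ by \eqref{rec}. Proposition \ref{Formula} and Lemmas \ref{Positive} and \ref{Compare} finish the proof.
\end{proof}

We turn to the dependence on the bias. Like A\"id\'ekon's argument and those of \cite{SWX,Sch}, ours differentiates the formula for the speed.
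However, we do not differentiate $R_\gamma$ in the bias $\gamma$. We replace it by an explicit upper bound $\hat R_\gamma$ that is exact at $\gamma=\beta$,
and then apply Lemma \ref{Compare}.

\begin{lemma}\label{Outward}
If $\beta>1$, then $v(\gamma,P)>v(\beta,P)$ for all $\gamma>\beta$ close enough to $\beta$.
\end{lemma}

\begin{proof}
Write $R=R_\beta$, $a=\beta-1$, $S=R+R'$ and $\Pi=RR'$. Thus $\Delta=1+S-a\Pi$, $aR\le1$ and $aK\le1$. We first show that
\begin{equation}\label{Klower}
K\ge\tfrac12E[R].
\end{equation}
Apply Lemma \ref{Exchange} with $\phi(r)=r$ and $\psi(r)=E[(2-aR')/\Delta(r,R')]$. By symmetry, and because $\Delta(R^+,R')=1+\Delta/\beta$,
\[
E[R\psi(R)]=1-E\Big[\frac1\Delta\Big],\qquad
\beta E[R^+\psi(R^+)]=E\Big[\frac{1+\Delta-aS/2}{1+\Delta/\beta}\Big]\ge1 .
\]
The last inequality holds since $\Delta\ge1+\max(R,R')\ge\beta S/2$. The lemma now gives $E[1/\Delta]\le1/(1+E[R])$.
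As $\Delta\le1+S$, we have $V_\beta(R)\le E[1/\Delta]$, and \eqref{Klower} follows from \eqref{defK}.

Take the minimizing flow in \eqref{thomson} at $\beta$, and put $\hat R_\gamma=\sum_j\gamma^{-j}q_j$. This variable is feasible for $\gamma$, and $\hat R_\gamma\ge R_\gamma$.
By Lemma \ref{Compare}, $v(\gamma,P)\ge V_\gamma(\hat R_\gamma)$, with equality at $\gamma=\beta$. Let a dot denote $-\gamma\,d/d\gamma$ at $\gamma=\beta$, along the
family $\hat R_\gamma$. All derivatives are bounded near $\beta$, and it suffices to prove that $\dot K>0$. Since $\beta^{-i}q_i\le1/\beta$ for $i\ge1$,
\[
R^2\le\beta^{-1}\sum_{j\ge1}(2j-1)\beta^{-j}q_j=\beta^{-1}(2\dot R-R),
\]
so $2\dot R\ge R(1+\beta R)$. Differentiating the identity $E[(S-2K)/\Delta]=0$ gives
\[
2\dot K\,E\Big[\frac1\Delta\Big]
=E\Big[\frac{2\dot R\,\big(1+aR'^2+2K(1-aR')\big)-\beta\Pi(S-2K)}{\Delta^2}\Big].
\]
The coefficient of $\dot R$ is positive. Inserting the lower bound for $\dot R$ and symmetrizing, we get
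\[
2\dot K\,E\Big[\frac1\Delta\Big]\ge\beta E\Big[\frac{KS-\Pi}{\Delta}\Big]
+E\Big[\frac{\frac12S(1+\beta S+a\Pi)-aK(S+2\Pi)}{\Delta^2}\Big].
\]
Because $R'/\Delta$ is nonincreasing in $R$, Chebyshev's inequality gives $E[\Pi/\Delta]\le\frac12E[R]\,E[S/\Delta]$. Also $\frac12\beta S^2>2\Pi\ge2aK\Pi$. Hence
\[
2\dot K\,E\Big[\frac1\Delta\Big]>\beta\Big(K-\frac{E[R]}2\Big)E\Big[\frac S\Delta\Big]+\Big(\frac12-aK\Big)E\Big[\frac S{\Delta^2}\Big].
\]
If $aK\le\frac12$, both terms are nonnegative, by \eqref{Klower}. If $aK>\frac12$, their sum is nonnegative, because $\Delta\ge1$ and
$\beta(K-\frac12E[R])\ge\frac\beta a(aK-\frac12)\ge aK-\frac12$.
\end{proof}

The case $\beta<1$ is more delicate. It will be reduced to the following elementary inequality.

\begin{lemma}\label{Elementary}
For $\beta,p,t\in(0,1)$ put
\begin{equation}\label{params}
\begin{gathered}
\tau=1-t,\qquad x=\frac tp-1,\qquad y=\frac{1-p}{(1+\beta)p},\qquad \tau_0=\beta py,\\
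e=x-\beta\tau=(1+\beta)(ty-\tau),\qquad D=b+(1+\beta)y .
\end{gathered}
\end{equation}
If $x\le y$ and $e\ge0$, then
\begin{align*}
F:={}&2y\big[y-bx+(y+b)(b\tau+\beta\tau^2)\big]\\
&-D\big[2e\big(1-(1+\beta\tau_0)t^2\big)+(1+2\beta)\tau^2\big]-\beta^2(1+\beta)y\tau t^2\ >\ 0 .
\end{align*}
\end{lemma}

\begin{proof}
Let $g=py$, $f=p(y+b)$, $w=\beta p$, $t_0=1-\tau_0$ and $\delta=t_0-t$. The definitions give
\begin{gather*}
\tau_0=\beta g\le f,\qquad f=1-\beta t_0=b+\beta\tau_0,\qquad t_0=w+f,\qquad t_0^2=p+gf,\\
(1+\beta)t_0=1+w,\qquad (1+\beta)f=1-\beta w,\qquad pD=1-w,\\
p(y-x)=\delta,\qquad pe=(1+\beta)(gf-t_0\delta),\qquad 1-(1+\beta\tau_0)t_0^2=\tau_0(1+t_0f).
\end{gather*}
In particular $t_0>\frac12$ and $1+\beta\tau_0=\beta+f$, and the hypotheses say that $0\le\delta\le\delta_*:=gf/t_0$. In these variables,
\begin{align*}
p^2F={}&2g(\beta g+b\delta)+2gf(b\tau+\beta\tau^2)-(1+2\beta)p(1-w)\tau^2-\beta(1+\beta)wg\tau t^2\\
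&-2(1-w)(1+\beta)(gf-t_0\delta)\big[\tau_0(1+t_0f)+(\beta+f)(2t_0\delta-\delta^2)\big].
\end{align*}
Substituting $\tau=\tau_0+\delta$ and $t=t_0-\delta$, we find $p^2F=F_0+F_1\delta+F_2\delta^2$, where
\begin{align*}
F_0={}&\beta g^2\big[2+2f^2-2(1-w)(1-\beta w)-2(1-w^2)f^2\\
&\qquad\quad-(1+2\beta)w(1-w)-w(1+w)(1-f)\big]\\
={}&\beta g^2wf(1+w+2wf),\\
F_1={}&2g\big[1-\beta f-f^2+w^2\big(3f^2+(2\beta-1)f-\beta\big)-(1+2\beta)w(1-w)\big]\\
&-\beta gw(1+w)(t_0-2\tau_0),\\
F_2={}&2\beta gf+\beta(1+\beta)wg(2t_0-\tau)\\
&+(1-w)\big[2(1+\beta)(\beta+f)(2t_0^2+gf-t_0\delta)-(1+2\beta)p\big].
\end{align*}
Here $F_0>0$. Also $F_2\ge0$, since $2t_0\ge1$, $\beta+f\ge1$, $t_0^2\ge p$ and $gf\ge t_0\delta$. So it suffices to prove that $F_0+F_1\delta_*>0$.
Using $\beta\tau_0=f-b$ and $\beta t_0=1-f$, we obtain
\[
\frac{F_0+F_1\delta_*}{2g\delta_*}=1-\beta f-f^2+w(f-2-\beta)+w^2\big(2f^2+(2\beta+1)f+2\beta\big).
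\]
After the substitution $\beta=(1-f)/(w+f)$, the right side becomes $f\Theta/t_0$, where
\[
\Theta=(f-w)(\tau_0-w^2)+2w^2ft_0\ \ge\ (f-w)\tau_0+w^3 .
\]
This is positive if $f\ge w$. If $f<w$, then $3w>w+f+\tau_0=1$, and $\tau_0\le f$ gives $\Theta\ge f^2-wf+w^3\ge w^2(w-\frac14)>0$.
\end{proof}

\begin{lemma}\label{Inward}
If $1/m<\beta<1$, then $v(\gamma,P)>v(\beta,P)$ for all $\gamma>\beta$ close enough to $\beta$.
\end{lemma}

\begin{proof}
We use the notation \eqref{series} and \eqref{defc} for $R=R_\beta$. By Lemmas \ref{Positive} and \ref{Compare}, all the $c_n$ are positive.
Define $\ell>0$ by $u=\beta^\ell$. Passing from $R$ to $R^+$ replaces $\ell$ by $\ell+1$.

\smallskip
\emph{Step 1: an upper bound for $R_\gamma$.}
Take the minimizing flow in \eqref{thomson} at $\beta$. Given the tree, let $M$ be an integer valued variable with $P(M\ge j)=q_j$. (It is the generation
at which two independent rays drawn from the flow separate.) For $\beta\le\gamma<1$ we have
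$1+(1-\gamma)\sum_{j\ge1}\gamma^{-j}q_j=E[\gamma^{-M}\mid\omega]$. By Jensen's inequality,
\[
1+(1-\gamma)R_\gamma\le E[\gamma^{-M}\mid\omega]\le E[\beta^{-M}\mid\omega]^{\log\gamma/\log\beta}=\gamma^{-\ell}.
\]
Thus $R_\gamma\le\hat R_\gamma:=(\gamma^{-\ell}-1)/(1-\gamma)$, with equality at $\gamma=\beta$. The moments associated with $\hat R_\gamma$ are $E[\gamma^{n\ell}]$.
Near $\gamma=\beta$ their derivatives are bounded uniformly in $n$, so the series \eqref{series} can be differentiated term by term. By continuity, the coefficient $c_1$ of
$\hat R_\gamma$ is positive for $\gamma$ near $\beta$, and then $v(\gamma,P)\ge V_\gamma(\hat R_\gamma)$ by Lemma \ref{Compare}. It remains to prove that
\[
\mathcal D:=b(1-H)\,\frac{d}{d\gamma}\log V_\gamma(\hat R_\gamma)\Big|_{\gamma=\beta}>0 .
\]

\smallskip
\emph{Step 2: the derivative.}
Put
\begin{gather*}
L_n=\frac b\beta E[\ell u^n],\qquad \Xi_n=nL_n+\frac{(n-1)b}{2\beta}\mu_n,\\
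h=\frac1{\mu_1^2}\sum_{n\ge1}\beta^{n-1}d_n^2,\qquad \zeta=\frac1{\mu_1^2}\sum_{n\ge1}\beta^{n-1}\mu_nd_n ,
\end{gather*}
and let $\partial$ denote $b\,d/d\gamma$ at $\gamma=\beta$. Then $\partial\mu_n=nL_n$ and $\partial A=2\sum_{n\ge1}\beta^{n-1}\mu_n\Xi_n$. Moreover
\[
\partial H=b\sum_{n\ge1}n\beta^{n-1}d_n^2-2\sum_{n\ge1}\eps_nnL_n=b\mu_1^2\zeta-2\sum_{n\ge1}\eps_n\Xi_n ,
\]
because $\sum_{n\ge1}(n-1)\eps_n\mu_n=\sum_{n\ge1}\beta^nd_n(\mu_n-nd_n)$. Now $\mathcal D=k\,\partial A+\partial H-(1-H)$ and $1-H=2\mu_1-\mu_1^2(1+\beta h)$. With \eqref{sumc}, this gives
\begin{equation}\label{deriv}
\mathcal D=2\sum_{n\ge1}c_n(\Xi_n-\mu_n)+\mu_1^2(1+\beta h+b\zeta).
\end{equation}

From now on we use the notation \eqref{params} with $p=\mu_2$ and $t=\mu_2/\mu_1$. Then $1+x=1/\mu_1$ and $e=\eps_1/\mu_1>0$.
Since $\kappa_1=x/(x+b)$ and $\kappa_2=y/(y+b)$, Lemma \ref{Positive} gives $x\le y$. So Lemma \ref{Elementary} applies. We also set
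\[
\kappa=\kappa_2,\qquad r=\frac1y,\qquad \rho=\frac{r(1+\beta\kappa)}2=\frac{D}{2y(y+b)},\qquad [n]=\frac{1-\beta^n}{b}.
\]

\smallskip
\emph{Step 3: a lower bound for $\Xi_n$.}
The function $u\log(1/u)/(1-u^2)$ is bounded and increasing on $(0,1)$. Hence, for $n\ge1$, Lemma \ref{Exchange} applies with $\phi=1-u^2$ and $\psi=\ell u^n/(1-u^2)$.
It gives $E[\ell u^n]\ge\kappa\beta^nE[(\ell+1)u^n]$. As $\kappa(1+rb)=1$, this can be written as
\begin{equation}\label{Llower}
L_n\ge\frac{\beta^{n-1}}{r+[n]}\,\mu_n ;\qquad\text{in particular } L_2\ge\tau_0\mu_2 .
\end{equation}
Using $\kappa(1+rb)=1$ again, we have
\[
\frac{(n+\rho)\beta^{n-1}}{r+[n]}+\frac{(n-1)b}{2\beta}-\frac{1+\kappa}2
=\frac{r(\beta^n-1+nb)+n(1+\beta^n)-(1+\beta)[n]}{2\beta(r+[n])}.
\]
The right side is nonnegative, by Bernoulli's inequality and because $(1+\beta)[n]=\sum_{j=0}^{n-1}(\beta^j+\beta^{n-j})\le n(1+\beta^n)$.
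Therefore $\Xi_n+\rho L_n\ge\frac12(1+\kappa)\mu_n$. In terms of $Q_n:=2\Xi_n-L_n-\mu_n$, this says that
\[
(1+2\rho)(\Xi_n-\mu_n)\ge\rho Q_n-\Big(\rho+\frac{1-\kappa}2\Big)\mu_n .
\]
Multiply by $2c_n>0$ and sum over $n$. By \eqref{sumc} and \eqref{deriv},
\begin{equation}\label{mixed}
(1+2\rho)\mathcal D\ge2\rho\sum_{n\ge1}c_nQ_n-(2\rho+1-\kappa)\mu_1+(1+2\rho)\mu_1^2(1+\beta h+b\zeta).
\end{equation}

\smallskip
\emph{Step 4: the sum $\sum c_nQ_n$.}
By the definition of $Q_n$,
\begin{equation}\label{Qn}
2\beta Q_n=E\big[\big((2n-1)b(2\ell+1)-1-\beta\big)u^n\big].
\end{equation}
Let $\sigma=\ell+\ell'+1$ and $z=\beta uu'=\beta^\sigma$. By symmetry,
\[
2\beta^2\cdot\beta^{n-1}\mu_nQ_n=E\big[\big((2n-1)b\sigma-1-\beta\big)z^n\big].
\]
Write $\beta=\exp(-2s)$. Since $\sigma\ge1$, we have $\sigma\tanh s\ge\tanh(\sigma s)$, which means that $\mathcal E:=b\sigma(1+z)-(1+\beta)(1-z)\ge0$. Now
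\begin{align*}
\sum_{n\ge1}\big((2n-1)b\sigma-1-\beta\big)z^n&=\frac{z\mathcal E}{(1-z)^2},\\
\sum_{n\ge2}\big((2n-1)b\sigma-1-\beta\big)z^n&=\frac{z\mathcal E}{(1-z)^2}-z\mathcal E+z^2\big(2+b(\ell+\ell')\big).
\end{align*}
Taking expectations and using \eqref{Llower}, we obtain
\begin{equation}\label{firstsum}
\sum_{n\ge1}\beta^{n-1}\mu_nQ_n\ge0,\qquad
\sum_{n\ge2}\beta^{n-1}\mu_nQ_n\ge\mu_2^2+\beta\mu_2L_2\ge\mu_2^2(1+\beta\tau_0).
\end{equation}

Next, the inequality $(2\ell+1)\sinh s\le\sinh((2\ell+1)s)$ means that $b(2\ell+1)\le u^{-1}-\beta u$. So by \eqref{Qn},
\[
2\beta Q_n\le(2n-1)(\mu_{n-1}-\beta\mu_{n+1})-(1+\beta)\mu_n .
\]
With $T_n=\beta^nd_n(\mu_n-\beta\mu_{n+1})=\beta^nd_n(\beta d_n+b\mu_n)$, we have $\eps_n(\mu_{n-1}-\beta\mu_{n+1})=T_{n-1}-T_n$. Summation by parts gives
\begin{gather*}
\sum_{n\ge2}(2n-1)(T_{n-1}-T_n)=T_1+2\sum_{n\ge1}T_n=\beta\mu_1^2\big(\tau(1-\beta t)+2\beta h+2b\zeta\big),\\
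\sum_{n\ge2}\eps_n\mu_n=\beta\mu_1^2(\tau-h).
\end{gather*}
Consequently,
\begin{equation}\label{secondsum}
2\sum_{n\ge2}\eps_nQ_n\le\mu_1^2\big[(1+3\beta)h+2b\zeta-\beta(1-t^2)\big].
\end{equation}
Since $c_1>0$, we have $k>e$. By the first inequality in \eqref{firstsum}, replacing $k$ by $e$ does not increase $\sum c_nQ_n$, and it removes the term $n=1$.
The second inequality in \eqref{firstsum} and \eqref{secondsum} then yield
\begin{equation}\label{cQ}
\frac2{\mu_1^2}\sum_{n\ge1}c_nQ_n\ge2et^2(1+\beta\tau_0)+\beta(1-t^2)-(1+3\beta)h-2b\zeta .
\end{equation}

\smallskip
\emph{Step 5: reduction to Lemma \ref{Elementary}.}
Insert \eqref{cQ} in \eqref{mixed}, and use $1/\mu_1=1+x$, $x=e+\beta\tau$ and $1-\kappa=b/(y+b)$. The result is
\begin{equation}\label{almost}
\begin{split}
2y(y+b)(1+2\rho)\frac{\mathcal D}{\mu_1^2}\ge{}&2y\big[y-bx+(y+b)(\beta h+b\zeta)\big]\\
&-D\big[2e\big(1-(1+\beta\tau_0)t^2\big)+\beta\tau^2+(1+\beta)h\big].
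\end{split}
\end{equation}
The sequence $(\mu_n)$ is log-convex, so $d_n\le\tau\mu_n$ for $n\ge1$, and $\zeta\ge h/\tau$. Also, $h$ is the mean of $(1-u)(1-u')/(1-\beta uu')$
when $u$ and $u'$ are independent and have the size-biased law of $u$, whose mean is $t$. This function is concave in each variable, so $h\le\tau^2/(1-\beta t^2)$. The first term of the series for $h$ is $\tau^2$. Thus
\begin{equation}\label{hbounds}
0\le h-\tau^2\le\frac{\beta t^2\tau^2}{1-\beta t^2}.
\end{equation}
After $\zeta$ is replaced by $h/\tau$, the right side of \eqref{almost} equals
\begin{equation}\label{last}
F+\beta^2(1+\beta)y\tau t^2-C(h-\tau^2),\qquad C:=(1+\beta)D-2y(y+b)\Big(\beta+\frac b\tau\Big).
\end{equation}
The condition $e\ge0$ means that $y/\tau\ge1+y$, and it implies $\tau\le y$. Writing $1-\beta t^2=b+\beta\tau(2-\tau)$ and using these two bounds, we find
\[
\beta(1+\beta)\frac y\tau(1-\beta t^2)-C\ \ge\ b^3+b\big(4-(1+\beta)^2\big)y+(2-\beta^2-\beta^3)y^2\ \ge\ 0 .
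\]
With \eqref{hbounds}, this gives $C(h-\tau^2)\le\beta^2(1+\beta)y\tau t^2$. So the expression in \eqref{last} is at least $F$, which is positive by Lemma \ref{Elementary}.
Hence $\mathcal D>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BiasThm}]
Write $v(\beta)=v(\beta,P)$ and let $\beta>1/m$. As $\gamma\uparrow\beta$, the resistance $R_\gamma$ decreases to a limit $R_{\beta-}\ge R_\beta$. Passing to the limit in \eqref{rec} shows that
$R_{\beta-}$ is a solution for $\beta$. By bounded convergence and Lemmas \ref{Positive} and \ref{Compare},
\begin{equation}\label{leftlimit}
\lim_{\gamma\uparrow\beta}v(\gamma)=V_\beta(R_{\beta-})\le V_\beta(R_\beta)=v(\beta).
\end{equation}
Similarly, if $m>1$, then $R_\gamma$ increases to a limit $R_{1+}\le R_1$ as $\gamma\downarrow1$, and
\begin{equation}\label{rightlimit}
\lim_{\gamma\downarrow1}v(\gamma)=V_1(R_{1+})\ge v(1).
\end{equation}
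Let $\beta_1<\beta_2$ lie both in $(1/m,1]$ or both in $(1,\infty)$, and put
\[
\beta_*=\sup\{\beta\in[\beta_1,\beta_2]:v(\beta)\ge v(\beta_1)\}.
\]
By \eqref{leftlimit}, $v(\beta_*)\ge v(\beta_1)$. Lemmas \ref{Outward} and \ref{Inward} rule out $\beta_*<\beta_2$. So $v$ is nondecreasing on each of the two intervals, and the same
lemmas show that it is strictly increasing there. Finally, \eqref{rightlimit} joins the two intervals.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Joint}]
In the coupling used for Theorem \ref{ProgenyThm}, the $k$th generation of $GW(P_1)$ contains that of $GW(P_2)$. Since there are no leaves, it is strictly larger with positive probability.
Hence $P_1^{(k)}\ne P_2^{(k)}$ and $P_1^{(k)}$ dominates $P_2^{(k)}$. As $m(P_1^{(k)})=m(P_1)^k$, Theorems \ref{ProgenyThm} and \ref{BiasThm} give
\[
v(\beta_1,P_1^{(k)})>v(\beta_1,P_2^{(k)})\ge v(\beta_2,P_2^{(k)}).\qedhere
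\]
\end{proof}

\end{document}
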